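\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\def\C{{\mathbb C}}
\def\D{{\mathbb D}}
\def\PP{{\mathbb P}}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cY{{\mathcal Y}}
\def\cZ{{\mathcal Z}}
\def\mik{{\mathfrak M}}
\def\trop{{\R^\flat}}
\def\arf{{\mathbf F}}
\def\eps{\varepsilon}
\def\sign{{\rm sign}}
\newcommand{\ie}{{\it i.e.\/}\ }
\newcommand{\cf}{{\it cf.\/}\ }

\begin{document}

\title{Quasi-algebraic closure at the real archimedean place}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an archimedean form of the theorems of Tsen and Lang. The Mikusinski field, which contains the real period rings of Connes and Consani, is a complete Witt model of the tropical real hyperfield, and we show that its complexification is $C_1$: a homogeneous convolution equation on the half-line has a non-trivial solution as soon as the number of unknowns exceeds the degree. The main step is the same statement for the field of meromorphic functions of bounded type in a disk, with an inequality for the Nevanlinna characteristic that replaces Tsen's bound on the degree. The proof uses the second variation of an extremal problem in Hardy space. Singular forms are reached through Yau's theorem and the asymptotics of degenerating volumes. It follows that the complex Mikusinski field has cohomological dimension one, and that isotropy of quadratic forms in at least three variables over the real one is decided in characteristic one.
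\end{abstract}

\tableofcontents

\section{Introduction}

This paper proves the counterpart, for the archimedean Witt construction of A.~Connes and C.~Consani \cite{CC}, of Lang's theorem on equations over Witt vectors. A field is quasi-algebraically closed, or $C_1$, when every form of degree $d\geq 1$ in $n>d$ variables has a non-trivial zero. This property forces the Brauer groups of all finite extensions to vanish (\cf \cite{Se}, II \S3). On the $p$-adic side the picture is as follows.
\begin{itemize}
\item For a perfect field $F$ of characteristic $p$, the field $W(F)[1/p]$ is complete, and $W(F)$ maps onto $F$ with a multiplicative section.
\item If $F$ is algebraically closed, then $W(F)[1/p]$ is $C_1$ (Lang \cite{La}).
\item The curve built from the rings of periods has trivial Brauer group, and Fargues conjectured that its function field is $C_1$ \cite{Fa}, as Tsen's theorem \cite{Ts} suggests.
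\end{itemize}
In \cite{CC} the role of $F$ is played by Viro's hyperfield $\trop$ \cite{V}, which has characteristic one. Witt vectors are replaced by $W$-models of $\trop$, \ie by fields with a homomorphism $\rho$ to $\trop$ and a multiplicative section $\tau$ of $\rho$. Completion then produces the convolution algebra $B^{b,+}_\infty$ of finite real measures on $[0,\infty)$, and the algebra $B^+_\infty$ of real measures $\mu$ such that $\int e^{-\alpha\xi}|d\mu(\xi)|<\infty$ for all $\alpha>0$. Both embed in the field $\mik$ of Mikusinski's operational calculus. The residue map $\rho$ is constructed in \cite{CC} only before completion, and the solvability of algebraic equations in the completed rings is not examined there.

We first check that $\mik$ has the formal properties of $W(F)[1/p]$. Its valuation $\nu$ is given by the lower bound of the support.

\vspace{.05in}

\textbf{Theorem}~{\em The field $\mik$ is complete for $\nu$ and formally real. The homomorphisms $\rho$ that make $(\mik,\rho,\tau)$ a $W$-model of $\trop$ correspond bijectively to the orderings of $\mik$.}

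\vspace{.05in}

This is a short deduction from classical results of Titchmarsh and Boehme. Our main result is the next one, in which a subscript $\C$ denotes complexification.

\vspace{.05in}

\textbf{Theorem}~{\em $(i)$~The field $\mik_\C$ is $C_1$.

$(ii)$~The field $\cN$ of quotients of bounded holomorphic functions in a disk, or in a half-plane, is $C_1$.

$(iii)$~A form of degree $d$ in $n>d$ variables over $B^{b,+}_\C$ has a non-trivial zero with coordinates in $L^2(0,\infty)\subset B^+_\C$.}

\vspace{.05in}

For instance, given any four continuous functions $a_i$ on $[0,\infty)$, of arbitrary growth, the convolution equation $\sum_1^4 a_i*x_i*x_i*x_i=0$ has a non-zero solution in complex continuous functions. The theorem also shows that the absolute Galois group of $\mik_\C$ has cohomological dimension at most one. We shall see that this group is not trivial.

The heart of the matter is $(ii)$. Tsen's proof counts the coefficients of polynomials, and no such count is available in a Hardy space. One can approximate the equation by polynomial equations and solve these, but the normalized solutions may tend to zero. One therefore needs a bound for the height
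$$
T(x)=\int_\T\log|x|\,dm-\log|x(0)|
$$
of a solution $x$ in the unit disk $\D$, where $m$ is the normalized Lebesgue measure on the circle $\T$. For a nonsingular complex form $P$ of degree $d$ let $V(P)$ be the mean value of $|x|^{2d-2}/|\nabla P(x)|^2$ on the projective hypersurface $P=0$.

\vspace{.05in}

\textbf{Theorem}~{\em Let $F_\zeta$ be a form of degree $d\geq2$ in $n>d$ variables, holomorphic in $\zeta$ near $\overline\D$, and nonsingular for $\zeta=0$ and for $\zeta\in\T$. The equation $F_\zeta(x(\zeta))=0$ has a bounded holomorphic solution with $x(0)\neq0$ and}
$$
2(n-d)\,T(x)\leq \log V(F_0)-\int_\T\log V(F_\zeta)\,dm.
$$

Since $V(tP)=|t|^{-2}V(P)$, this has the same shape as the bound $(n-d)\deg x\leq \deg F$ that Tsen's count gives for polynomials. The argument has three steps.
\begin{enumerate}
\item One maximizes the size of $x(0)$ among solutions of norm one. The second variation shows that no solution of the linearized equation does better than $x$, whereas the theory of shift-invariant subspaces produces a better one if $T(x)$ is large.
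\item One measures size with K\"ahler metrics of prescribed volume form. This removes the dependence on the distance from $x(0)$ to the points where $\nabla F_0$ is small.
\item One smooths a singular form. The two terms on the right of the inequality then diverge at the same rate, and their difference stays bounded.
\end{enumerate}

The idea of applying Tsen's count to the linearized equation is taken from the recent work of Beraldo on nonreal function fields \cite{Be}. Averaging a second variation over a complex line goes back to Frankel \cite{Fr}. The volume asymptotics of the third step are of the type studied by Boucksom and Jonsson \cite{BJ}; we prove the version with parameters that we need. For the related problem of approximating holomorphic sections of rationally connected fibrations on compact sets, where growth plays no part, we refer to Benoist and Wittenberg \cite{BW}.

In Section~\ref{witt} we treat $\mik$ as a $W$-model. Sections~\ref{hardy}, \ref{height} and \ref{singular} carry out the three steps. In Section~\ref{periods} we return to the rings of periods, derive the Galois theoretic consequences and state what remains open. Appendix~\ref{table} compares the results with the $p$-adic ones.

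\section{The Mikusinski field as a complete $W$-model}\label{witt}

In this section we show that $\mik$ is the completion of the field generated by the rings of periods, and we determine its residue maps.

Let $\cL$ be the Frechet space of real locally integrable functions on $[0,\infty)$, with the seminorms $p_k(f)=\int_0^k|f|$. We write $fg$ for the convolution product and $\nu(f)$ for the lower bound of the support of $f$. Titchmarsh's theorem \cite{T} states that $\nu(fg)=\nu(f)+\nu(g)$, both in $\cL$ and in $\cL_\C$. The fields of fractions are $\mik$ and $\mik_\C=\mik(\sqrt{-1})$, and $\nu$ extends to a real valuation on them. A Radon measure $\mu$ on $[0,\infty)$ is identified with the fraction $(\mu*f)/f$. The section $\tau$ of \cite{CC} is
$$
\tau(a)=\sign(a)\,\delta_{-\log|a|}\quad (a\neq 0),\qquad \tau(0)=0,
$$
where $\delta_t$ is the Dirac mass at $t\geq 0$ and $\delta_{-t}=\delta_t^{-1}$. The Frobenius automorphism $\arf_\lambda$, $\lambda>0$, is the direct image under $\xi\mapsto\lambda\xi$.

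We identify an element of $B^+_\C$ with its Laplace transform on the half-plane $\Re(z)>0$, so that $\arf_\lambda f(z)=f(\lambda z)$. If $f$ is bounded and holomorphic in this half-plane, the Paley--Wiener theorem shows that $f/(1+z)$ is the transform of a function of $L^2(0,\infty)$. Hence
\begin{equation}\label{incl}
{\rm Frac}(B^{b,+}_\C)\subset\cN\subset {\rm Frac}(B^+_\C)\subset\mik_\C .
\end{equation}

The following lemma is due to Boehme \cite{Bo}. We include a proof.

\begin{lem}\label{boehme}
Any sequence $(g_j)_{j\geq1}$ in $\cL$ with $\nu(g_j)=0$ has a non-zero common multiple in $\cL$. The same holds in $\cL_\C$.
\end{lem}
\begin{proof}
A continuous linear form on $\cL$ can be written $f\mapsto (fw)(t)$, where $t>0$ and $w$ is bounded with support in $[0,t]$. If it vanishes on $g_j\cL$, then $g_jw=0$ on $[0,t]$, and $w=0$ by Titchmarsh's theorem. Thus $g_j\cL$ is dense in $\cL$.

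Start from $f_0$ with $p_1(f_0)=1$, and choose $f_k$ inductively so that
$$
p_k\big(g_{j+1}\cdots g_{k-1}(g_kf_k-f_{k-1})\big)\leq 4^{-k},\qquad 0\leq j<k .
$$
For each $j\geq0$ the products $g_{j+1}\cdots g_kf_k$ converge, as $k\to\infty$, to some $u_j\in\cL$. One has $u_0=g_1\cdots g_ju_j$, and $u_0\neq0$ since $p_1(u_0-f_0)\leq 1/3$.
\end{proof}

\begin{prop}\label{complete}
$(i)$~The fields $\mik$ and $\mik_\C$ are complete for $\nu$.

$(ii)$~All the fields in \eqref{incl} are dense in $\mik_\C$.
\end{prop}
\begin{proof}
$(i)$~It is enough to sum a series $\sum a_j$ with $0\leq\nu(a_j)\to\infty$. After translating numerator and denominator, we can write $a_j=f_j/g_j$ with $\nu(g_j)=0$. Let $u\neq0$ be a common multiple of the $g_j$. The $ua_j$ are locally integrable functions whose supports go to infinity. Their sum $f$ is locally finite, and $\sum a_j$ converges to $f/u$.

$(ii)$~A function $f\in\cL_\C$ is the $\nu$-adic limit of its restrictions to $[0,t]$, which are finite measures.
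\end{proof}

The hyperfield $\trop$ is the set $\R$ with its usual product. The sum $a\smile b$ is the term of larger modulus if $|a|\neq|b|$, it is $a$ if $a=b$, and it is the interval $[-|a|,|a|]$ if $a=-b$. A homomorphism $\rho:\mik\to\trop$ is a multiplicative map with $\rho(0)=0$, $\rho(1)=1$ and $\rho(f+g)\in\rho(f)\smile\rho(g)$.

\begin{thm}\label{model}
$(i)$~The field $\mik$ is formally real.

$(ii)$~The formula $\rho(f)=\sign(f)\,e^{-\nu(f)}$ defines a bijection from the orderings of $\mik$ to the homomorphisms $\rho:\mik\to\trop$ such that $\rho\circ\tau={\rm id}$.

$(iii)$~No ordering of $\mik$ is invariant under all the $\arf_\lambda$.
\end{thm}
\begin{proof}
$(i)$~Assume that $\sum f_i^2=0$ in $\cL$ with $f_1\neq0$, and take $t>2\nu(f_1)$. Let $h_i$ be the Laplace transform of the restriction of $f_i$ to $[0,t]$. Then $\sum h_i^2$ is the transform of an integrable function that vanishes on $[0,t]$. Hence $h_1(z)^2\leq Ce^{-tz}$ for real $z>0$. The entire function $e^{tz/2}h_1(z)$ has exponential type and is bounded on the imaginary axis and on the positive real axis. By the Phragm\'en--Lindel\"of principle it is bounded for $\Re(z)\geq0$. The Paley--Wiener theorem gives $\nu(f_1)\geq t/2$, a contradiction.

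$(ii)$~By completeness $1+f$ is a square when $\nu(f)>0$. Every ordering therefore satisfies
\begin{equation}\label{convex}
\nu(f)>\nu(g)\implies |f|<|g| .
\end{equation}
The associated map $\rho$ is multiplicative, and $\rho\circ\tau={\rm id}$ because $\tau(a)$ is a square for $a>0$. If $\nu(f)>\nu(g)$, then $\rho(f+g)=\rho(g)$. If $\rho(f)=\rho(g)$, then $|f+g|\geq|f|$, so that $\rho(f+g)=\rho(f)$ by \eqref{convex}. If $\rho(f)=-\rho(g)$, then $|\rho(f+g)|\leq|\rho(f)|$. Thus $\rho$ is a homomorphism.

Conversely, given $\rho$, the set $\{\rho>0\}$ is the positive cone of an ordering. Since $\smile$ is the maximum on positive numbers, $\rho$ is non-decreasing on this cone. For $f>0$ and $0<a<e^{-\nu(f)}<b$, one has $\tau(a)<f<\tau(b)$ by \eqref{convex}. It follows that $\rho(f)=e^{-\nu(f)}$.

$(iii)$~The function $f(z)=\cos(\log z)$ is bounded for $\Re(z)>0$ and real on the real axis, so it belongs to $\mik$. For $\lambda=e^\pi$ one has $\arf_\lambda f=-f$.
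\end{proof}

\section{An extremal problem in Hardy space}\label{hardy}

In this section and the next two we replace the half-plane by the disk $\D$, with variable $\zeta$. We fix $n>d\geq2$. We refer to \cite{Ga} for the Hardy spaces $H^2$, $H^\infty$ and for the factorization into inner and outer functions. For vectors in $\C^n$, we denote by $|x|$ the hermitian norm and by $g\cdot x=\sum g_ix_i$ the bilinear pairing. The norm of $(H^2)^n$ is $\|x\|$. The cross product $\theta$ of $v_1,\ldots,v_{n-1}\in\C^n$ is defined by
$$
\theta\cdot w=\det(w,v_1,\ldots,v_{n-1}),
$$
and $|\theta|^2$ is the Gram determinant of the $v_i$.

\subsection{The linear equation}

The following form of the Beurling--Lax theorem \cite{Lax} takes the place of the count of coefficients.

\begin{lem}\label{linear}
Let $g\in(H^\infty)^n$ be a non-zero vector whose coordinates have no common inner factor. For almost all $\zeta\in\T$, let $L_\zeta$ be a hermitian form on the hyperplane $g(\zeta)\cdot v=0$, measurable in $\zeta$, with $C^{-1}|v|^2\leq L_\zeta(v)\leq C|v|^2$. Let $M$ be the closure in $(H^2)^n$ of the $\C[\zeta]$-module generated by the vectors $k_{ij}=g_ie_j-g_je_i$. There exist bounded elements $v_1,\ldots,v_{n-1}$ of $M$ such that

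$(i)$~the $v_i(\zeta)$ are orthonormal for $L_\zeta$, for almost all $\zeta\in\T$;

$(ii)$~their cross product $\theta$ satisfies $g=h\theta$ with $h\in H^\infty$.
\end{lem}
\begin{proof}
$(i)$~Endow $M$ with the inner product $\int L_\zeta\,dm$. Multiplication by $\zeta$ is an isometry of $M$ and $\bigcap\zeta^kM=0$. Thus $M=\bigoplus_{k\geq0}\zeta^kE$, where $E=M\ominus\zeta M$. Let $(v_i)$ be an orthonormal basis of $E$. The Fourier coefficients of non-zero index of $L_\zeta(v_i,v_j)$ vanish, so this function equals $\delta_{ij}$ almost everywhere. In particular the $v_i$ are bounded and $\dim E\leq n-1$.

Each $v\in M$ has the form $\sum a_iv_i$ with $a_i\in H^2$. Since $\sum|a_i|^2=L_\zeta(v)$ on $\T$, the $a_i$ are bounded when $v$ is bounded. The $k_{ij}$ span a hyperplane at each point where $g\neq0$, and therefore $\dim E=n-1$.

$(ii)$~For fixed $i$, the cross product of the $k_{ij}$, $j\neq i$, is $\pm g_i^{n-2}g$. Expressing these vectors in terms of the $v_j$ gives $g_i^{n-2}g=b_i\theta$ with $b_i\in H^\infty$. Hence $g=h\theta$, where $h\in\cN$ and $hg_i^{n-2}\in H^\infty$ for all $i$. The inner denominator of $h$ divides every $g_i^{n-2}$, so it is constant. On $\T$ the function $|\theta|$ is bounded below by $(i)$, so $|h|=|g|/|\theta|$ is bounded there. Thus $h\in H^\infty$.
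\end{proof}

\subsection{Nonsingular forms}

A complex form $P$ is nonsingular when $\nabla P(x)\neq0$ for all $x\neq0$. If $F$ is a form with holomorphic coefficients, we write $F_\zeta$ for its value at $\zeta$. A {\em solution} of $F$ is a holomorphic map $x:\D\to\C^n$ such that $F_\zeta(x(\zeta))=0$ for all $\zeta$.

\begin{thm}\label{nonsing}
Let $F$ be a form of degree $d$ in $n$ variables over $H^\infty$, with $F_0$ nonsingular. Let
$$
a=\min_{|y|=1}|\nabla F_0(y)|,\qquad A=\sup_{\zeta\in\D,\ |y|=1}|\nabla F_\zeta(y)| .
$$
Then $F$ has a solution $x\in(H^2)^n$ with $\|x\|\leq1$ and $|x(0)|^{n-d}\geq a/A$.
\end{thm}
\begin{proof}
Let $Z_N$ be the cone of polynomial vectors $y$ of degree $<N$ such that $F_\zeta(y(\zeta))=O(\zeta^N)$. By Hensel's lemma it contains vectors with $y(0)\neq0$. Let $x\in Z_N$ maximize $|x(0)|$ subject to $\|x\|=1$, and put
$$
\lambda=|x(0)|>0,\qquad g(\zeta)=\nabla F_\zeta(x(\zeta)).
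$$
Since $g(0)\neq0$, the map $v\mapsto g\cdot v$ is surjective modulo $\zeta^N$. So $Z_N$ is a complex manifold near $x$, and its tangent space is given by $g\cdot v=O(\zeta^N)$.

Let $y_t$ be a holomorphic curve in $Z_N$ with $y_0=x$ and velocity $v$. The function $|y_t(0)|^2-\lambda^2\|y_t\|^2$ has a maximum at $t=0$. Applying $\partial_t\bar\partial_t$ we get
\begin{equation}\label{second}
|v(0)|\leq\lambda\|v\| .
\end{equation}
This inequality extends to all $v\in(H^2)^n$ with $g\cdot v=0$. Indeed the truncation of such a vector to degree $<N$ is tangent to $Z_N$, has the same value at $0$, and has norm at most $\|v\|$.

Let $S$ be the greatest common inner factor of the $g_i$. We apply Lemma~\ref{linear} to $g/S$ and to the standard hermitian form. The $v_i$ are orthonormal in $(H^2)^n$. By \eqref{second}, the eigenvalues of the Gram matrix of the $v_i(0)$ are at most $\lambda^2$, so that $|\theta(0)|\leq\lambda^{n-1}$. On $\T$ one has $|\theta|=1$ and $|h|=|g|\leq A|x|^{d-1}$. By subharmonicity and Jensen's inequality,
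$$
|h(0)|\leq\exp\int\log|h|\,dm\leq A\|x\|^{d-1}=A .
$$
Since $g=Sh\theta$, we obtain
$$
a\lambda^{d-1}\leq|g(0)|\leq A\lambda^{n-1},
$$
\ie $\lambda^{n-d}\geq a/A$. This bound does not depend on $N$. As $N\to\infty$, a subsequence of the maximizers converges uniformly on compact subsets of $\D$, and the limit is the required solution.
\end{proof}

\section{K\"ahler metrics and the height inequality}\label{height}

The constant $a$ of Theorem~\ref{nonsing} tends to zero when the form becomes singular. In this section we repeat the extremal argument with metrics for which the determinant can be computed exactly.

\subsection{The potential of a nonsingular form}

Let $P$ be a nonsingular complex form of degree $d$ in $n$ variables. Let $X_P\subset\PP^{n-1}$ be its hypersurface and $\hat X_P\subset\C^n\setminus\{0\}$ the cone over $X_P$. With $\sigma$ the Fubini--Study volume of $X_P$, normalized to mass one, we set
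\begin{equation}\label{volume}
V(P)=\int_{X_P}\frac{|x|^{2d-2}}{|\nabla P(x)|^2}\,d\sigma .
\end{equation}
Yau's theorem \cite{Y} states that on a compact connected K\"ahler manifold each smooth positive volume form of the right total mass is the volume form of a unique K\"ahler form in a given class. There is therefore a unique smooth function $u$ on $X_P$ with $\int u\,d\sigma=0$ such that, for
$$
\phi_P(x)=e^{u(x)}|x|^2,\qquad x\in\hat X_P,
$$
the form $\omega=i\partial\bar\partial\log\phi_P$ is K\"ahler on $X_P$ and
\begin{equation}\label{yau}
\omega^{n-2}=\frac{|x|^{2d-2}}{V(P)\,|\nabla P(x)|^2}\,\big(i\partial\bar\partial\log|x|^2\big)^{n-2}.
\end{equation}
The linearization of \eqref{yau} is a Laplace equation, so $u$ depends smoothly on $P$ by the implicit function theorem. We put $\phi_P(0)=0$.

\begin{lem}\label{determinant}
The Levi form $L$ of $\phi_P$ at $x\in\hat X_P$ is positive definite. For tangent vectors $v_1,\ldots,v_{n-1}$ at $x$, with cross product $\theta$, one has
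$$
\det\big(L(v_i,v_j)\big)=\frac{\phi_P(x)^{n-1}}{V(P)\,|x|^{2(n-d)}}\cdot\frac{|\theta|^2}{|\nabla P(x)|^2}.
$$
\end{lem}
\begin{proof}
Viewing $\omega$ as a hermitian form, one has $L=\phi_P\,(|\partial\log\phi_P|^2+\omega)$. The kernel of $\omega$ is spanned by the radial vector $x$, on which $\partial\log\phi_P$ takes the value $1$. Thus $L$ is positive definite, and its determinant in a basis $(x,w_1,\ldots,w_{n-2})$ is $\phi_P^{n-1}\det\omega(w_i,w_j)$.

The same computation applies to the function $|x|^2$, whose Levi form is the standard one. By \eqref{yau}, the ratio of the two determinants is
$$
\Big(\frac{\phi_P(x)}{|x|^2}\Big)^{n-1}\frac{|x|^{2d-2}}{V(P)\,|\nabla P(x)|^2}.
$$
This ratio is independent of the basis, and the determinant of the standard form on the $v_i$ is $|\theta|^2$.
\end{proof}

\subsection{The height of an extremal solution}

\begin{thm}\label{ineq}
Let $F$ be a form of degree $d$ in $n$ variables whose coefficients are holomorphic near $\overline\D$. Assume that $F_\zeta$ is nonsingular for $\zeta=0$ and for all $\zeta\in\T$. Then $F$ has a solution $x$ with $|x|\leq1$ on $\D$, $x(0)\neq0$, and
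\begin{equation}\label{mainineq}
2(n-d)\log\frac1{|x(0)|}\leq\log V(F_0)-\int_\T\log V(F_\zeta)\,dm .
\end{equation}
\end{thm}
\begin{proof}
{\em A reduction.} Consider the manifold of triples $(\zeta,y,H)$ with $\zeta\in\D$, $y\neq0$, $H$ a complex form of degree $d$, and $F_\zeta(y)+H(y)=0$. By Sard's theorem almost every $H$ is a regular value of the projection to the last factor. The function $V$ is continuous on nonsingular forms, so Montel's theorem allows one to pass to the limit $H\to0$ in the conclusion. Replacing $F$ by $F+H$, we may thus assume that
\begin{equation}\label{total}
(\partial_\zeta F_\zeta(y),\nabla F_\zeta(y))\neq0\quad\text{whenever}\quad \zeta\in\D,\ y\neq0,\ F_\zeta(y)=0 .
\end{equation}

{\em Existence of an extremal solution.} Choose $0<r_0<1$ such that $F_\zeta$ is nonsingular for $r_0\leq|\zeta|\leq1$. Write $\phi_\zeta=\phi_{F_\zeta}$. For a solution $y\in(H^2)^n$ put
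$$
I(y)=\int_\T\phi_\zeta(y(\zeta))\,dm,
$$
a quantity comparable to $\|y\|^2$. We claim that $I$ is lower semicontinuous for the locally uniform convergence of solutions that are bounded in $(H^2)^n$.

The form $i\partial\bar\partial\log\phi_\zeta$, taken in all the variables, lives on the family of the $X_{F_\zeta}$ over the compact annulus $r_0\leq|\zeta|\leq1$, and it is positive along the fibers. It becomes positive after adding $\Lambda\, i\,d\zeta\wedge d\bar\zeta$ with $\Lambda$ large. Hence $e^{\Lambda(|\zeta|^2-1)}\phi_\zeta(y(\zeta))$ is subharmonic in the annulus for every solution $y$. Its mean $I_r(y)$ on the circle of radius $r$ is a convex function of $\log r$. It tends to $I(y)$ as $r\to1$, by dominated convergence and the maximal theorem for $H^2$. Thus
$$
I_r(y)\leq t\,I_{r_0}(y)+(1-t)\,I(y),\qquad t=\frac{\log r}{\log r_0}.
$$
The claim follows by passing to the limit in $y$ and then letting $r\to1$.

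Consequently $\phi_0(y(0))$ attains its maximum $\lambda$ on the set of solutions with $I(y)\leq1$, at some $x$. By Theorem~\ref{nonsing} one has $\lambda>0$. By homogeneity
\begin{equation}\label{extremal}
\phi_0(y(0))\leq\lambda\,I(y)\quad\text{for every solution}\ y\in(H^2)^n .
\end{equation}
Divide $x$ by the greatest common inner factor of its coordinates, and by the outer function of modulus $\phi_\zeta(x)^{1/2}$ on $\T$. Both have modulus at most one at the origin, the second by Jensen's inequality. The quotient is therefore again extremal. We may thus assume that $x$ is bounded, that it has no common inner factor, and that $\phi_\zeta(x)=1$ almost everywhere on $\T$.

{\em The gradient.} Put $g(\zeta)=\nabla F_\zeta(x(\zeta))$. The vector $x$ has no zero in $\D$. Differentiating the equation gives $\partial_\zeta F_\zeta(x)+g\cdot x'=0$, so $g$ has no zero either, by \eqref{total}. Since $F_\zeta$ is nonsingular over the annulus, it follows that $|x|^{d-1}\leq C|g|$ on the whole disk. A common inner factor of the $g_i$ would then divide all the $x_i^{d-1}$, and so it is constant.

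Let $L_\zeta$ be the Levi form of $\phi_\zeta$ at $x(\zeta)$. For almost all $\zeta\in\T$ the pair $(\zeta,x(\zeta))$ lies in the compact set $\{\phi_\zeta=1\}$. Hence Lemma~\ref{linear} applies to $g$ and $L_\zeta$, and we use its notation.

{\em The second variation.} Let $v=\sum p_{ij}k_{ij}$ with $p_{ij}\in\C[\zeta]$. This vector is the value along $x$ of the holomorphic vector field
$$
\sum p_{ij}(\zeta)\big(\partial_iF_\zeta(y)\,e_j-\partial_jF_\zeta(y)\,e_i\big)
$$
on $\C^n$, which annihilates $F_\zeta$. Since $x$ is bounded, the flow of this field carries $x$ to a holomorphic family $x_t$ of bounded solutions, defined for all small $t\in\C$. By \eqref{extremal} the function $\lambda I(x_t)-\phi_0(x_t(0))$ has a minimum at $t=0$. The boundary values of $x_t$ stay in a compact subset of $\C^n\setminus\{0\}$, so we may apply $\partial_t\bar\partial_t$ under the integral. We obtain
\begin{equation}\label{levi}
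L_0(v(0))\leq\lambda\int_\T L_\zeta(v)\,dm .
\end{equation}
By continuity this holds for all $v\in M$.

{\em Conclusion.} Applying \eqref{levi} to the linear combinations of the $v_i$ gives $\det L_0(v_i(0),v_j(0))\leq\lambda^{n-1}$. On $\T$ one has $\det L_\zeta(v_i,v_j)=1$. We now use Lemma~\ref{determinant}, together with $g=h\theta$, $\phi_0(x(0))=\lambda$, and $\phi_\zeta(x)=1$ on $\T$. The two relations become
$$
|h(0)|^2\geq\frac{1}{V(F_0)\,|x(0)|^{2(n-d)}},\qquad
|h|^2=\frac{1}{V(F_\zeta)\,|x|^{2(n-d)}}\quad\text{on}\ \T .
$$
The inequality $\log|h(0)|\leq\int\log|h|\,dm$ then reads
$$
2(n-d)\,T(x)\leq\log V(F_0)-\int_\T\log V(F_\zeta)\,dm .
$$
Dividing $x$ by the outer function of modulus $|x|$ on $\T$, we get \eqref{mainineq}.
\end{proof}

\section{Singular forms and degenerating volumes}\label{singular}

In this section we show that the right hand side of \eqref{mainineq} remains bounded when a singular family is smoothed. We fix a nonsingular complex form $G$ of degree $d$ in $n$ variables.

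\begin{lem}\label{asymp}
Let $S$ be an irreducible closed subvariety of the space of complex forms of degree $d$ in $n$ variables. There exist a polynomial $\delta$, with $U=\{s\in S\mid\delta(s)\neq0\}$ non-empty, and a function $\gamma(\eps)>0$ with the following properties.

$(i)$~For $s$ in a compact subset of $U$ and $\eps>0$ small enough, $s+\eps G$ is nonsingular and $V(s+\eps G)/\gamma(\eps)$ lies between two positive constants.

$(ii)$~For each $R>0$ there are $c_R,e_R>0$ such that
$$
\liminf_{\eps\to0}\frac{V(s+\eps G)}{\gamma(\eps)}\geq c_R\,|\delta(s)|^{e_R},\qquad s\in U,\ |s|\leq R .
$$
\end{lem}
\begin{proof}
The discriminant $D(s,\eps)$ of $s+\eps G$ is a non-zero polynomial in $\eps$ over the coordinate ring of $S$. Start with a smooth Zariski open set $U\subset S$ on which its lowest non-zero coefficient does not vanish. For $s$ in a compact subset of $U$ and $\eps\neq0$ small, one then has $D(s,\eps)\neq0$.

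Let $\cZ\subset U\times\C\times\PP^{n-1}$ be the closure of the smooth family of hypersurfaces $X_{s+\eps G}$ over $\{\eps D\neq0\}$. By Hironaka's theorem \cite{Hi} there is a projective birational morphism $\cY\to\cZ$, which is an isomorphism over $\{\eps D\neq0\}$, such that $\cY$ is smooth and the divisor $\sum m_iE_i$ of $\eps$ has simple normal crossings. By generic smoothness we can shrink $U$ to a set $\{\delta\neq0\}$ over which $\cY$ and all the non-empty intersections $E_J=\bigcap_{i\in J}E_i$ are smooth and surjective.

The Poincar\'e residue trivializes the bundle $K\otimes\cO(n-d)$ on each nonsingular $X_P$. Its squared norm for the Fubini--Study metric on $\cO(n-d)$ is the measure integrated in \eqref{volume}, up to a constant that depends only on $n$ and $d$. Taking the exterior product of the residue with $d\eps$ we obtain a rational section $\eta$ of $K_{\cY/U}\otimes\cO(n-d)$. Up to a constant, $V(s+\eps G)$ is the density at $\eps$ of the direct image in $\C$ of the measure $|\eta|^2$ on $\cY_s$. Near $\{\eps=0\}$ the divisor of $\eta$ has the form $\sum a_iE_i$, with $a_i\in\Z$.

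Put $c_i=(a_i+1)/m_i$ and $c=\min c_i$. Among the sets of indices $J$ such that $E_J\neq\emptyset$ and $c_i=c$ for all $i\in J$, fix one of maximal cardinality $b+1$. We set
$$
\ell=-\log|\eps|^2,\qquad \gamma(\eps)=e^{(1-c)\ell}\,\ell^{\,b}.
$$

$(i)$~Near each point of $\{\eps=0\}$ there are holomorphic coordinates $(s,y_1,\ldots,y_p,w)$ on $\cY$ in which, after renumbering the $E_i$,
$$
\eps=\prod y_i^{m_i},\qquad |\eta|^2=\psi\prod|y_i|^{2a_i}\,dA(y)\,dA(w).
$$
Here $\psi$ is continuous and positive, and $dA$ is Lebesgue measure. Use the variables $t_i=-m_i\log|y_i|^2$. For a compact set $\Delta$, the contribution of the region $\{|y_i|<r,\ w\in\Delta\}$ to $V(s+\eps G)$ is
\begin{equation}\label{chart}
\kappa\,e^{\ell}\int_{\Sigma}e^{-\sum c_it_i}\,\bar\psi\;dt_2\cdots dt_p,\qquad
\Sigma=\Big\{\sum t_i=\ell,\ \ t_i>-m_i\log r^2\Big\}.
\end{equation}
The constant $\kappa>0$ depends only on $n$, $d$ and the $m_i$. The function $\bar\psi$ is obtained by averaging $\psi$ over the arguments of the $y_i$ compatible with that of $\eps$, and integrating over $\Delta$.

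At most $b+1$ of the $c_i$ in \eqref{chart} are equal to $c$, and the others are larger. Hence \eqref{chart} is $O(\gamma(\eps))$. By properness, finitely many such regions cover the fibers when $s$ lies in a compact set and $\eps$ is small. This gives the upper bound.

Let $E^\circ\subset E_J$ be the set of points that lie on no other $E_i$. It meets every fiber of $E_J\to U$. In a chart centered on $E^\circ$ one has $p=b+1$, all the $c_i$ equal $c$, and the volume of $\Sigma$ is asymptotic to $\ell^b/b!$. This gives the lower bound, locally uniformly in $s$.

$(ii)$~Choose an integer $q>0$ with $qc\in\Z$. The section $\eta^{\otimes q}/\eps^{qc}$ has a pole of order exactly $q$ along each $E_i$, $i\in J$. Its residue is a nowhere vanishing algebraic section of $(K_{E^\circ/U}\otimes\cO(n-d))^{\otimes q}$. The norm of this residue, raised to the power $2/q$, is a measure $\mu_s$ on $E^\circ_s$, equal to $\psi(s,0,w)\,dA(w)$ in the above charts.

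Take finitely many disjoint compact sets $\Delta\subset E^\circ_s$, each contained in a chart. For small $r$ the corresponding regions are disjoint. We add their contributions \eqref{chart}, let $\eps\to0$, then let $r\to0$, and finally take the supremum over the sets $\Delta$. The result is
\begin{equation}\label{mass}
\liminf_{\eps\to0}\frac{V(s+\eps G)}{\gamma(\eps)}\geq\frac{\kappa}{b!}\,\mu_s(E^\circ_s).
\end{equation}

Embed $E_J$ as a closed subvariety of $U\times\PP^N$, and let $k$ be the dimension of its fibers. The density of $\mu_s$ with respect to the Fubini--Study volume of the fiber is a positive, continuous, semialgebraic function $f$ on $E^\circ$. Let $r(s)$ be the supremum of the $r\in(0,\frac12)$ for which some ball of $E_{J,s}$ of chordal radius $r$ is contained in $\{f\geq r\}\subset E^\circ$. The function $r(s)$ is semialgebraic. It is locally bounded below by positive constants, because $E^\circ\to U$ is open and surjective.

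Lelong's theorem (\cf \cite{Ch}, \S15) states that a $k$-dimensional analytic subset of a ball of radius $r$, passing through the center, has volume at least a constant times $r^{2k}$. Hence $\mu_s(E^\circ_s)\geq c'\,r(s)^{2k+1}$, with $c'>0$ independent of $s$. Finally,
$$
t\mapsto\inf\{r(s)\mid s\in S,\ |s|\leq R,\ |\delta(s)|\geq t\}
$$
is a positive, non-decreasing, semialgebraic function of $t>0$. On bounded intervals it is therefore bounded below by a constant times a power of $t$ (\cf \cite{BCR}, \S2.6). Together with \eqref{mass} this proves $(ii)$.
\end{proof}

\begin{thm}\label{nevan}
The field $\cN={\rm Frac}(H^\infty)$ is $C_1$.
\end{thm}
\begin{proof}
The case $d=1$ is linear algebra. Let $F$ be a form of degree $d\geq2$ in $n>d$ variables. After clearing denominators we may assume that its coefficients are in $H^\infty$, say $|F_\zeta|\leq R$. The Zariski closure $S$ of $\{F_\zeta\mid\zeta\in\D\}$ is irreducible, since $H^\infty$ is an integral domain. Let $\delta$ and $\gamma$ be given by Lemma~\ref{asymp}. The holomorphic function $\delta(F_\zeta)$ is not identically zero. Using an automorphism of $\D$ we may assume that $\delta(F_0)\neq0$.

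Take $r<1$ such that $\delta(F_\zeta)\neq0$ for $|\zeta|=r$. For small $\eps>0$, Theorem~\ref{ineq} applies to the form $F_{r\zeta}+\eps G$. It gives a solution $x_{r,\eps}$ bounded by one, with
$$
2(n-d)\log\frac1{|x_{r,\eps}(0)|}\leq\log\frac{V(F_0+\eps G)}{\gamma(\eps)}-\int_\T\log\frac{V(F_{r\zeta}+\eps G)}{\gamma(\eps)}\,dm .
$$
By Lemma~\ref{asymp} $(i)$, the first term on the right is bounded and Fatou's lemma applies to the integral. Using Lemma~\ref{asymp} $(ii)$ and then subharmonicity, we get
$$
\limsup_{\eps\to0}\ 2(n-d)\log\frac1{|x_{r,\eps}(0)|}\leq C-e_R\int_\T\log|\delta(F_{r\zeta})|\,dm\leq C-e_R\log|\delta(F_0)|,
$$
where $C$ is independent of $r$.

By Montel's theorem, $F$ therefore has a solution on the disk $|\zeta|<r$ which is bounded by one and whose norm at $0$ is bounded below independently of $r$. Letting $r\to1$ and using Montel's theorem again, we obtain a non-zero bounded solution on $\D$.
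\end{proof}

\section{Equations over the rings of periods}\label{periods}

In this section we transfer Theorem~\ref{nevan} to the Mikusinski field. We need a special case of Greenberg's theorem \cite{Gr}, in the form for non-discrete valuations due to Moret-Bailly \cite{MB}. Its proof is short.

\begin{lem}\label{green}
Let $K$ be a field of characteristic zero, complete for a non-trivial real valuation $\nu$, and let $F$ be a form over $K$. Let $x_j\in K^n$ be vectors whose coordinates have non-negative valuation, one of them being equal to $1$. If $\nu(F(x_j))\to\infty$, then $F$ has a non-trivial zero in $K$.
\end{lem}
\begin{proof}
After passing to a subsequence and permuting the variables, we may assume that the first coordinate of each $x_j$ is $1$. Fix a free ultrafilter on the set of indices. For each $P\in K[X_1,\ldots,X_n]$ the sequence $\nu(P(x_j))$ is bounded below. The polynomials for which it tends to infinity along the ultrafilter thus form a prime ideal $\mathfrak p$. This ideal contains $F$ and $X_1-1$.

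Let $k$ be the height of $\mathfrak p$. By generic smoothness there are $P_1,\ldots,P_k\in\mathfrak p$, a $k\times k$ minor $J\notin\mathfrak p$ of their Jacobian matrix, and $Q\notin\mathfrak p$ such that $Q\,\mathfrak p\subset(P_1,\ldots,P_k)$. Along a suitable subsequence $\nu(J(x_j))$ and $\nu(Q(x_j))$ are bounded, while $\nu(P_i(x_j))\to\infty$ for all $i$. Newton's lemma then gives, for large $j$, common zeros $y_j$ of the $P_i$ with $y_j-x_j\to0$. For large $j$ one has $Q(y_j)\neq0$, so $y_j$ is a zero of $\mathfrak p$.
\end{proof}

\begin{thm}\label{main}
Let $F$ be a form of degree $d\geq1$ in $n>d$ variables.

$(i)$~If the coefficients of $F$ are in $\mik_\C$, then $F$ has a non-trivial zero in $\mik_\C$.

$(ii)$~If they are measures with $\int e^{-\alpha\xi}|d\mu(\xi)|<\infty$ for some $\alpha\geq0$, then $F$ has a non-trivial zero whose coordinates are functions $x_i$ with $e^{-\alpha\xi}x_i\in L^2(0,\infty)$. In particular a form over $B^{b,+}_\C$ has a non-trivial zero in $B^+_\C$.
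\end{thm}
\begin{proof}
$(i)$~By Proposition~\ref{complete} there are forms $F_j$ over $\cN$ that converge to $F$. By Theorem~\ref{nevan} each $F_j$ has a non-trivial zero $x_j$, which we divide by a coordinate of least valuation. Then $F(x_j)=(F-F_j)(x_j)$ tends to zero, and Lemma~\ref{green} applies.

$(ii)$~The Laplace transforms of the coefficients are bounded for $\Re(z)>\alpha$. By Theorem~\ref{nevan} there is a non-zero bounded holomorphic solution in this half-plane. We divide it by $1+z$ and apply the Paley--Wiener theorem.
\end{proof}

In $(i)$ one can clear the denominators of a zero and then convolve with the constant function $1$. The coordinates of the zero become continuous functions on $[0,\infty)$.

For the real field we use a theorem of Scheiderer \cite{Sc}. Let $K$ be a field of characteristic zero such that $K(\sqrt{-1})$ has cohomological dimension at most one. Then a homogeneous space of a connected linear algebraic group over $K$ has a $K$-point as soon as it has a point over each real closure of $K$.

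\begin{cor}\label{galois}
$(i)$~Every finite extension of $\mik_\C$ has trivial Brauer group, and the absolute Galois group of $\mik_\C$ has cohomological dimension exactly one.

$(ii)$~Let $n\geq3$ and $a_1,\ldots,a_n\in\mik^\times$. The form $\sum a_ix_i^2$ has a non-trivial zero in $\mik$ if and only if, for each $\rho$ as in Theorem~\ref{model}, the relation
$$
0\in\rho(a_1)x_1^2\smile\cdots\smile\rho(a_n)x_n^2
$$
has a non-trivial solution in $\trop$.

$(iii)$~Every sum of squares in $\mik$ is a sum of two squares.
\end{cor}
\begin{proof}
$(i)$~The vanishing of the Brauer groups and the upper bound hold for every $C_1$ field (\cite{Se}, II \S3). If $\mik_\C$ were algebraically closed, then $\mik$ would be real closed. Its unique ordering would contradict Theorem~\ref{model} $(iii)$.

$(ii)$~The relation has a non-trivial solution exactly when the $\rho(a_i)$ do not all have the same sign. By Theorem~\ref{model} $(ii)$, the condition says that the form is indefinite at every ordering. The quadric is homogeneous under the special orthogonal group, so Scheiderer's theorem applies.

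$(iii)$~If $a\neq0$ is a sum of squares, the form $x_1^2+x_2^2-ax_3^2$ has a non-trivial zero by $(ii)$. One has $x_3\neq0$ because $\mik$ is formally real.
\end{proof}

\begin{rem}{\rm
For a form over $B^+_\C$, Theorem~\ref{main} $(ii)$ gives a zero in each of the Banach algebras of which $B^+_\C$ is the projective limit. We do not obtain a single zero that lies in all of them, so we have not proved that ${\rm Frac}(B^+_\C)$ is $C_1$, although it lies between the two $C_1$ fields $\cN$ and $\mik_\C$. The obstacle is that Lemma~\ref{linear} controls only one boundary circle at a time. Nor do we treat general rationally connected varieties over $\cN$ or $\mik_\C$.
}\end{rem}

\appendix

\section{Table of comparison with the $p$-adic case}\label{table}

In the left column $F$ is an algebraically closed field of characteristic $p$.

\begin{center}
\renewcommand{\arraystretch}{1.6}
\begin{tabular}{|c|c|}
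\hline
$p$-{\bf adic place} & {\bf Real place}\\
\hline
$W(F)[1/p]$, complete for $v_p$ & $\mik$, complete for $\nu=\inf{\rm Support}$\\
\hline
Teichm\"uller lift $[a]$ & $\tau(a)=\sign(a)\,\delta_{-\log|a|}$\\
\hline
the residue map $W(F)\to F$ & one map $\rho:\mik\to\trop$ for each ordering\\
\hline
$W(F)[1/p]$ is $C_1$ \cite{La} & $\mik_\C$ is $C_1$ (Theorem~\ref{main})\\
\hline
$C_1$ conjecture for the curve \cite{Fa} & $\cN$ is $C_1$ (Theorem~\ref{nevan})\\
\hline
\end{tabular}
\end{center}

\end{document}
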